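# The multidimensional polynomial Szemerédi theorem holds with explicit bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove explicit bounds in the Bergelson–Leibman theorem, for every polynomial pattern in every dimension. Let $P_1,\dots,P_t:\mathbb Z\to\mathbb Z^d$ be polynomials of degree at most $D$, with no constant term and with integer coefficients of size at most $k$. We show that every subset of $\{1,\dots,N\}^d$ of density at least $1/m$ contains a configuration $x+P_1(n),\dots,x+P_t(n)$ with $n\ge1$, once $N$ exceeds a function of $k$ and $m$ at level $(2d+1)D+O(1)$ of the Ackermann hierarchy. For fixed $d$ and $D$ the bound is thus primitive recursive in the pattern and the density together.

The proof is a finitary density increment argument with three ingredients. The first is Shelah's bound in the polynomial Hales–Jewett theorem. The second is a generalized von Neumann theorem, which shows that a set avoiding the pattern correlates with a dual function. The third, which is the main new step, is a tiling theorem. It decomposes space into long polynomial grids on which a given dual function is almost constant, and uses no regularity lemma or inverse theorem.

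## 1. Introduction

Szemerédi's theorem [24] on arithmetic progressions was extended by Furstenberg and Katznelson [6] to homothetic copies of any finite subset of $\mathbb Z^d$, and then by Bergelson and Leibman [5] to polynomial configurations. Call a finite collection $(P_j)_{j\in J}$ of polynomial maps $\mathbb Z\to\mathbb Z^d$ with integer coefficients and $P_j(0)=0$ a *polynomial shape*. It has *degree* at most $D$ if each $P_j$ does, and *height* at most $k$ if all the coefficients lie in $[-k,k]$. A *constellation* of this shape is a tuple $(x+P_j(n))_{j\in J}$ with $x\in\mathbb Z^d$ and $n\ge1$. We write $[N]:=\{1,\dots,N\}$.

**Theorem 1.1** (Bergelson–Leibman [5]). *For every polynomial shape in $\mathbb Z^d$ and every $\delta>0$, if $N$ is large enough then every subset of $[N]^d$ of density at least $\delta$ contains a constellation of that shape.*

How large must $N$ be? For linear shapes, Ackermann-type bounds come from the hypergraph removal lemma [8, 14, 19], which also underlies Tao's theorem on constellations in the Gaussian primes [26]. They come too from the density Hales–Jewett theorem [17], for which a recent preprint of Shelah [22] announces a primitive recursive bound.

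Neither method applies to general polynomial shapes, and the ergodic proof of Theorem 1.1 gives no explicit value of $N$. (Towsner [29] bounded the ordinal height of the tower of factors that it needs.) Gowers [7] asked for a quantitative proof. Good bounds have since been found for several special families, for instance in [18, 15, 2] when $d=1$ and in [11, 10, 20] when $d\ge2$. To our knowledge, no explicit bound of any size was known for the general theorem; see [16, Section 3] and the introduction of [20].

We give such a bound here. We measure it on the usual scale, writing $\Psi^{(t)}$ for the $t$-fold iterate of $\Psi$.

**Definition 1.2** (Levels). Let $\mathrm{Ack}_1(x):=2x$ and $\mathrm{Ack}_{j+1}(x):=\mathrm{Ack}_j^{(x)}(1)$. For $j\ge2$, a function of positive integers $x_1,\dots,x_r$ has *level $j$* if it is at most $\mathrm{Ack}_j^{(C)}(x_1+\dots+x_r)$ for some constant $C$. Functions of level $2$ are called *elementary*.

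Functions of level $j$ are closed under sums, products and composition. If $\Psi$ has level $j$, then $(t,x)\mapsto\Psi^{(t)}(x)$ has level $j+1$, because $\mathrm{Ack}_j^{(t)}(x)\le\mathrm{Ack}_{j+1}(x+t)$. A function has some level exactly when it has a primitive recursive upper bound.

Throughout, $C_0\ge2$ is the absolute constant of Theorem 2.3 below. Our main result is the following.

**Theorem 1.3** (Explicit polynomial Szemerédi theorem, combinatorial version). *For all $d,D\ge1$ there is a function $N_{d,D}(k,m)$ of level $(2d+1)D+C_0$ with the following property. If $N\ge N_{d,D}(k,m)$, then every subset of $[N]^d$ of density at least $1/m$ contains a constellation of every polynomial shape of degree at most $D$ and height at most $k$.*

In particular it suffices that
$$N\ge \mathrm{Ack}_{(2d+1)D+C_0+1}(k+m+C_{d,D}),$$
where $C_{d,D}$ depends only on $d$ and $D$. The level does not depend on the number of points in the shape.

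Transference arguments for the primes, such as [9, 26, 27], need a lower bound on the number of constellations. For polynomial shapes a uniform lower bound is known to exist by compactness [4], and we can make it explicit.

**Theorem 1.4** (Expectation version). *For all $d,D\ge1$ there is a function $R(k,m)$ of level $(2d+1)D+C_0$ with the following property. Let $T$ be a measure-preserving action of $\mathbb Z^d$ on a probability space $(\Omega,\mu)$, let $\mu(A)\ge1/m$, and let $(P_j)_{j\in J}$ have degree at most $D$ and height at most $k$. Then*
$$\frac1M\sum_{n=1}^M\mu\Big(\bigcap_{j\in J}T^{-P_j(n)}A\Big)\ge\frac1{R(k,m)}\qquad\text{for all }M\ge R(k,m).$$

The proof has three stages. First we lift the problem to a lattice with a weighted dilation, where the patterns and the sets on which we seek a density increment are objects of one kind, called grids. Next we show that a set with no grid of a given size correlates with a dual function in the sense of [9, 26]. This uses Bergelson's PET induction [3] and the concatenation principle of Tao and Ziegler [28], in the Cauchy–Schwarz form due to Kuca [13] and to Kravitz, Kuca and Leng [12]. We include proofs, because we need the dependence on the pattern. Finally we tile space by long grids on which the dual function is almost constant.

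The last stage draws on two older ideas. Tiling a structured set by means of the theorem in one dimension less goes back to Ajtai and Szemerédi [1] and is central in [17]. Treating a compact extension by a colouring theorem is the method of [6, 5], and Tao [25] applied it to dual functions in a finitary setting.

To combine these ideas we work with nested level sets of dual functions of increasing order. Each level set is measured only relative to the one containing it, somewhat as in Shkredov's work on corners [23]. As a result, no parameter at a given order depends on the parameters at lower orders, and the order of the dual function does not affect the level of the bound. This matters because the induction on dimension calls the theorem for patterns whose size depends on the density.

**Notation.** We write $\mathbb E_{x\in S}$ for the average over a finite set $S$. A function is *bounded* if it takes values in $[-1,1]$. Two random variables are *$\varepsilon$-close* if their probabilities of lying in any given set differ by at most $\varepsilon$. The constants $C$ in Definition 1.2 may depend on $d$ and $D$, but on nothing else.

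## 2. Grids

**Definition 2.1** (Grids). A *weight vector* is a tuple $e=(e_1,\dots,e_d)$ with entries in $[D]$. For $n\ge1$ and $x\in\mathbb Z^d$ put
$$n\circ x:=(n^{e_1}x_1,\dots,n^{e_d}x_d),\qquad B_N:=\prod_{i=1}^d\{0,\dots,N^{e_i}-1\}.$$
An *$L$-grid* of *step* $n$ is a set $x+n\circ B_L$. A non-zero vector $v\in\mathbb Z^d$ is *homogeneous* if all the coordinates in its support have the same weight. In that case $n\circ v\in\mathbb Zv$.

The map $y\mapsto x+n\circ y$ sends $L$-grids to $L$-grids and multiplies their steps by $n$. If $d\ge1$ and $L\ge2$, an $L$-grid contained in $B_N$ has step at most $N$.

**Theorem 2.2** (Grid version). *For every weight vector $e$ there is a function $N_e(k,m)$ of level $2d+D+C_0$ such that, whenever $N\ge N_e(k,m)$, every subset of $B_N$ of density at least $1/m$ contains a $k$-grid.*

*Proof of Theorems 1.3 and 1.4 assuming Theorem 2.2.* Give the $j$-th factor of $(\mathbb Z^d)^D$ the weight $j$, and let $\phi:(\mathbb Z^d)^D\to\mathbb Z^d$ add up the factors. The polynomials $n\mapsto\phi(n\circ\sigma)$ with $\sigma\in\{-k,\dots,k\}^{dD}$ are exactly those of degree at most $D$ and height at most $k$ that vanish at $0$.

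Put $N_0:=N_e(2k+1,2m)$, which has level $2dD+D+C_0$. Every subset of $B_{N_0}$ of density at least $1/2m$ contains a set
$$y+n\circ\{-k,\dots,k\}^{dD}\qquad\text{with }y\in B_{N_0},\ n\in[N_0].\tag{1}$$

Suppose $A\subseteq[N]^d$ has density at least $1/m$ and $N\ge2mdDN_0^D$. Averaging over $x\in[N]^d$, we find $x$ such that $\{y\in B_{N_0}:x+\phi(y)\in A\}$ has density at least $1/2m$. Theorem 1.3 now follows from (1).

For Theorem 1.4, fix an integer $a\ge1$. The set $\{y\in B_{N_0}:T^{\phi(a\circ y)}\omega\in A\}$ has density at least $1/2m$ for a set of $\omega$ of measure at least $1/2m$. Applying the pigeonhole principle to the pair $(y,n)$ in (1), we find $n\in[N_0]$ with
$$\mu\Big(\bigcap_jT^{-P_j(an)}A\Big)\ge\frac1{2mN_0|B_{N_0}|}.$$
Now sum over $a\le M/N_0$. Each integer arises as $an$ at most $N_0$ times, so we may take $R:=4mN_0^3|B_{N_0}|$. ∎

The one substantial result that we quote is Shelah's form of the polynomial Hales–Jewett theorem [21]. It provides a primitive recursive function $f^*(D,a,r)$ with the following property. Let $\Lambda$ be a set of size $a$, let $K\ge f^*(D,a,r)$, and let $\mathcal M$ be the family of non-empty subsets of $[K]$ with at most $D$ elements. For every $r$-colouring of $\Lambda^{\mathcal M}$ there are a set $w\subseteq[K]$ with $|w|\ge D$, and values $\eta(u)\in\Lambda$ for the sets $u\not\subseteq w$, such that all extensions $\eta\in\Lambda^{\mathcal M}$ in which $\eta(u)$ depends only on $|u|$ for $u\subseteq w$ have the same colour. We use it in the following form.

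**Theorem 2.3** (Colouring theorem). *There is an absolute constant $C_0\ge2$ such that, for every weight vector $e$, there is a function $W_e(L,r)$ of level $C_0$ for which every $r$-colouring of $B_{W_e(L,r)}$ has a monochromatic $L$-grid.*

*Proof.* Write $n^j=\sum_{s=1}^Da_{j,s}\binom ns$ for $j\in[D]$, where $a_{j,s}\le D^D$ counts the surjections from $[j]$ to $[s]$. Take $\Lambda:=\{0,\dots,D^DL^D\}^d$, $K:=f^*(D,|\Lambda|,r)$ and $W_e(L,r):=2^KD^DL^D$. Give $\eta$ the colour of $\sum_u\eta(u)$.

With $n:=|w|$, Shelah's theorem gives $x$ such that all the points $x+\sum_s\binom ns\lambda_s$ with $\lambda_s\in\Lambda$ have the same colour. For $\sigma\in B_L$, the choice $\lambda_s=(a_{e_i,s}\sigma_i)_{i\le d}$ gives the point $x+n\circ\sigma$. ∎

## 3. Dual functions, and overview of the proof of Theorem 2.2

From now on we fix a weight vector $e$ with $d\ge1$. In this section we state the two remaining ingredients and deduce Theorem 2.2 from them. The first converts a polynomial average into a linear one in homogeneous directions.

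**Theorem 3.1** (Generalized von Neumann theorem). *There is a function $K=K(k,m)$ of level $D+1$ with the following property. Let $k\ge2$ and $M\ge K$, let $Z$ be a finite quotient of $\mathbb Z^d$, and let $f_\sigma$, for $\sigma\in B_k$, be bounded functions on $Z$ with*
$$\Big|\mathbb E_{x\in Z}\,\mathbb E_{n\in[M^3]}\prod_{\sigma\in B_k}f_\sigma(x+n\circ\sigma)\Big|\ge\frac1m .$$
*Let $f$ be any one of the $f_\sigma$. Then there are homogeneous vectors $w_1,\dots,w_s\in[-K,K]^d$ with $2\le s\le K$, and bounded functions $b_a(x,t)$ with $b_a$ independent of $t_a$, such that*
$$\mathbb E_{x\in Z}\,\mathbb E_{t\in[M]^s}\,f(x+t_1w_1+\dots+t_sw_s)\prod_{a=1}^sb_a(x,t)\ge\frac1K .\tag{2}$$

The second ingredient concerns the following functions.

**Definition 3.2** (Dual functions). Let $p$ be a prime, let $X:=\mathbb F_p^d$, and let $v_1,\dots,v_s\in\mathbb Z^d$ be primitive homogeneous vectors. For $0\le j\le s$, let $\mathcal D_j$ be the set of functions
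$$F(x)=\mathbb E_{h\in\mathbb F_p^j}\prod_{\omega\in\{0,1\}^j\setminus\{0\}}f_\omega(x+\omega\cdot h),\qquad \omega\cdot h:=\sum_{i\le j}\omega_ih_iv_i,$$
where the $f_\omega$ are bounded functions on $X$. In particular $\mathcal D_0=\{1\}$.

For example, $\mathcal D_1$ consists of all bounded functions that are constant in the direction $v_1$. These are arbitrary functions of $d-1$ variables, which explains the hypothesis of the next theorem.

**Theorem 3.3** (Tiling theorem). *Let $\lambda\ge C_0$. Suppose that the conclusion of Theorem 2.2 holds, with a function of level $\lambda$, for each weight vector obtained by deleting one entry of $e$. Then there is an increasing function $\Theta$ of level $\lambda+1$ with the following property.*

*Let $2\le L\le Q$, let $v_1,\dots,v_s\in[-Q,Q]^d$ be as in Definition 3.2 with $s\ge1$, and let $F\in\mathcal D_s$. Then there is a random triple $(y,n,c)$ with*
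$$y\in X,\qquad 1\le n\le\big(\Theta^{(s)}(Q)\big)^s,\qquad c\in[-1,1],$$
*such that, for an independent uniform $\sigma\in B_L$, the point $y+n\circ\sigma$ is $5/Q$-close to uniform on $X$ and*
$$\mathbb E\,|F(y+n\circ\sigma)-c|\le5/Q .$$

The bound on $n$ does not involve $p$, and $\Theta$ does not depend on $s$.

*Proof of Theorem 2.2 assuming Theorems 3.1 and 3.3.* We induct on $d$, the case $d=0$ being trivial. So Theorem 3.3 applies with $\lambda:=2(d-1)+D+C_0$. We may assume that $\Theta(x)\ge2^x$ and $k\ge2$.

We claim that there is a function $K_1=K_1(k,m)$ of level $D+1$ for which the following holds.

> If $L\ge2$, $N\ge\Theta^{(K_1)}(L)$, and $A\subseteq B_N$ has density $\alpha\ge1/m$ and contains no $k$-grid, then $A$ has density at least $\alpha+1/K_1$ on some $L$-grid in $B_N$.

Identifying that $L$-grid with $B_L$ gives a denser set with no $k$-grid. This cannot happen $K_1$ times in a row. So the claim gives the theorem with $N_e(k,m):=\Theta^{(K_1^2)}(2)$, which has level $\lambda+2$.

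To prove the claim, let $K$ be the function of Theorem 3.1 evaluated at $(k,\,2|B_k|m^{|B_k|})$, and put
$$\beta:=\big(K(8K^2)^{d+K}\big)^{-2^K},\qquad\varepsilon:=\beta/20,\qquad Q:=L+K+5/\varepsilon,$$
$$V:=\big(L\,(\Theta^{(K)}(Q))^K\big)^D,\qquad M:=K+4dV/\varepsilon .$$
We assume that $N\ge2dkM^3m^{|B_k|}$. This threshold is at most $\Theta^{(K_1)}(L)$ for a suitable $K_1\ge4/\beta$ of level $D+1$.

*Step 1: non-uniformity.* Identify $B_N$ with $Z:=\prod_i\mathbb Z/N^{e_i}\mathbb Z$. A $k$-grid can lie in $A\subseteq Z$ only if it wraps around. Hence
$$\mathbb E_{x\in Z}\,\mathbb E_{n\in[M^3]}\prod_{\sigma\in B_k}1_A(x+n\circ\sigma)\le\frac{dkM^3}N\le\frac12\alpha^{|B_k|}.$$
Let $f:=1_A-\alpha$, and replace the factors $1_A$ by $\alpha$ one at a time. One of the $|B_k|$ differences satisfies the hypothesis of Theorem 3.1, with $f$ among the functions. So (2) holds.

*Step 2: localization.* Choose a prime $p$ with $4K^2M<p\le8K^2M$. For $x\in X$ let $\tilde x$ be its representative in $(-p/2,p/2)^d$, and for $z\in Z$ put $f_z(x):=f(z+\tilde x)$.

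In (2), replace $x$ by $z+y$ with $z\in Z$ and $y\in[M]^d$. The point $y+\sum t_aw_a$ lies in $(-p/2,p/2)^d$. Since $s\ge2$, the conditions $y\in[M]^d$ and $t_a\in[M]$ can be absorbed into the functions $b_a$. Thus
$$\mathbb E_{z\in Z}\,\mathbb E_{y\in X}\,\mathbb E_{t\in\mathbb F_p^s}\,f_z\Big(y+\sum_at_aw_a\Big)\prod_ab_a'(z,y,t)\ge\frac1K\Big(\frac Mp\Big)^{d+s},$$
with $b'_a$ bounded and independent of $t_a$. One application of the Cauchy–Schwarz inequality for each $t_a$ removes the $b'_a$ and gives
$$\mathbb E_{z\in Z}\,\mathbb E_{x\in X}f_z(x)F_z(x)\ge\beta .$$
Here $F_z\in\mathcal D_s$ is the dual function with every $f_\omega$ equal to $f_z$, and $v_a$ is $w_a$ divided by the greatest common divisor of its entries. Since $p>K$, the vectors $v_a$ and $w_a$ span the same line in $X$.

*Step 3: the increment.* Choose $z\in Z$ uniformly, and then choose $(y,n,c)$ by applying Theorem 3.3 to $F_z$. Put $\Delta:=\mathbb E_{\sigma\in B_L}f_z(y+n\circ\sigma)$. Since $5/Q\le\varepsilon$ and $f$ has mean zero,
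$$\mathbb E\,c\Delta\ge\beta-3\varepsilon,\qquad\mathbb E\,\Delta\ge-2\varepsilon .$$

Call a pair $(z,x)$ *interior* if the cube of radius $V$ about $\tilde x$ lies in $(-p/2,p/2)^d$, and the cube of radius $V$ about the representative of $z+\tilde x$ in $B_N$ lies in $B_N$. The proportion of pairs that are not interior is at most $2dV/p+2dV/N\le\varepsilon$.

So, with probability at least $1-2\varepsilon$, the pair $(z,y+n\circ\sigma)$ is interior for some $\sigma\in B_L$. When this happens, $\Delta$ is the mean of $f$ on a genuine $L$-grid in $B_N$. These outcomes contribute at least $\beta-9\varepsilon\ge\beta/2$ to $\mathbb E(1+c)\Delta$. Since $0\le1+c\le2$, one of them has $\Delta\ge\beta/4$. ∎

Theorem 3.1 is proved in Sections 4 and 5, and Theorem 3.3 in Sections 6–8. Neither proof uses the other.

## 4. Concatenation of cut norms

Differencing a polynomial average produces directions that need not be homogeneous. If $e=(1,2)$, for instance, one meets directions such as $(1,2h)$, and the quotient of $\mathbb Z^2$ by such a vector carries no dilation. Two of these directions together do span a homogeneous vector. The next lemma lets us combine them.

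Let $g$ be a bounded function on a finite product of finite sets, and let $\mathcal J$ be a family of sets of coordinates. Define the *cut norm*
$$\|g\|_{\mathcal J}:=\max\Big|\mathbb E\,g\prod_{J\in\mathcal J}b_J\Big|,$$
where each $b_J$ is bounded and independent of the coordinates in $J$. Enlarging $\mathcal J$ cannot decrease this quantity.

**Lemma 4.1** (Concatenation). *Let $I$ be a finite set. For $i\in I$, let $\mathcal K_i$ be a family of sets of coordinates, and let $J_{1,i},\dots,J_{s,i}$ be sets of coordinates. Suppose that*
$$\mathbb E_{i\in I}\|g\|_{\mathcal K_i\cup\{J_{1,i},\dots,J_{s,i}\}}\ge\gamma .$$
*Put $t:=2^s$. For $\mathbf i\in I^t$, let $\mathcal J(\mathbf i)$ consist of the members of $\mathcal K_{i_1},\dots,\mathcal K_{i_t}$ and the sets $J_{l,i_a}\cup J_{l,i_b}$ with $l\le s$ and $a<b\le t$. Then*
$$\mathbb E_{\mathbf i\in I^t}\|g\|_{\mathcal J(\mathbf i)}\ge\gamma^{4^{t-1}}.$$

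*Proof.* First let $s=1$, and write $J_i:=J_{1,i}$. In a product attaining the $i$-th cut norm, let $\Pi_i$ be the product of the factors belonging to $\mathcal K_i$. Let $u_i$ be the average of $g\Pi_i$ over the coordinates in $J_i$. The $i$-th cut norm is at most $\mathbb E|u_i|$, so
$$\mathbb E_i\,\mathbb E\,g\Pi_iu_i=\mathbb E_i\,\mathbb E\,u_i^2\ge\gamma^2 .$$
By the Cauchy–Schwarz inequality,
$$\mathbb E_{i,j}\,\mathbb E\,u_i\Phi_{ij}\ge\gamma^4,\qquad\text{where }\Phi_{ij}:=\Pi_i\Pi_ju_j .$$

The function $u_i$ does not depend on the coordinates in $J_i$. We can therefore freeze those coordinates in $\Phi_{ij}$ so that the resulting function $\Phi_{ij}'$ satisfies
$$\mathbb E\,u_i\Phi_{ij}\le\mathbb E\,u_i\Phi'_{ij}=\mathbb E\,g\Pi_i\Phi'_{ij}.$$
The frozen copy of $u_j$ is independent of the coordinates in $J_i\cup J_j$. So the right side is at most $\|g\|_{\mathcal K_i\cup\mathcal K_j\cup\{J_i\cup J_j\}}$, which proves the case $s=1$.

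Now let $s>1$. Apply the case $s=1$ to $J_{s,i}$, treating the other sets as members of $\mathcal K_i$. This gives an average over two indices $i,j$. For fixed $j$, apply the case $s-1$ to the sets $J_{1,i},\dots,J_{s-1,i}$, again treating all the other sets as members of $\mathcal K_i$. Then fix the new indices and do the same for $J_{1,j},\dots,J_{s-1,j}$.

The result is an average over $t$ indices of the cut norm for a subfamily of $\mathcal J(\mathbf i)$. By Jensen's inequality it is at least $\gamma$ to the power $4\cdot(4^{t/2-1})^2=4^{t-1}$. ∎

## 5. A generalized von Neumann theorem

We now prove Theorem 3.1. Call a quantity *controlled* if it is bounded by a function of $(k,m)$ of level $D+1$. We may assume that $M$ exceeds any controlled quantity that arises. A controlled integer $H$ will be chosen in Step 3.

*Step 1: linearization.* Let $h=(h_1,\dots,h_r)$ be indeterminates. Degrees and leading terms of elements of $\mathbb Z[n,h]^d$ are taken with respect to $n$. A *system* is a set $\mathcal P\subseteq\mathbb Z[n,h]^d$ with at least two elements, one of which is marked $P_0$, such that:

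- the $i$-th coordinate of each member is zero or a form of total degree $e_i$ in $(n,h)$;
- each member, and each difference of distinct members, has positive degree;
- no member has larger degree than $P_0$.

Define
$$\Lambda(\mathcal P):=\mathbb E_{h\in[H]^r}\sup\Big|\mathbb E_{x\in Z}\,\mathbb E_{n\in[M^3]}f(x+P_0(n,h))\prod_{P\ne P_0}f_P(x+P(n,h))\Big|,$$
where the supremum is over bounded functions $f_P$. Subtracting one polynomial from all the members does not change this expression. We start with $r=0$ and the system $\{n\circ(\sigma+(1,\dots,1)):\sigma\in B_k\}$, marking the member that carries $f$. For this system $\Lambda\ge1/m$.

If every $P-P_0$ with $P\ne P_0$ has degree $1$, we stop. Otherwise we choose a member $P_*\ne P_0$ as follows.

- If some member has a leading term different from that of $P_0$, let $P_*$ be such a member of least degree.
- If not, let $P_*$ maximize the degree of $P_0-P_*$.

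In both cases $P_0-P_*$ has the largest degree among all differences of members, and this degree is at least $2$.

Take new indeterminates $h',h''$. Let $\mathcal P'$ consist of the polynomials
$$(P-P_*)(n+h',h)\quad\text{and}\quad(P-P_*)(n+h'',h)\qquad(P\ne P_*),$$
omitting the second when $P-P_*$ has degree $1$. Mark $(P_0-P_*)(n+h',h)$. This is again a system. Indeed, two members arising from different $P$ differ in positive degree, as one sees by setting $h'=h''=0$. Two members arising from the same $P$ differ in degree $\deg(P-P_*)-1\ge1$.

In $\Lambda(\mathcal P)$, subtract $P_*$ from every member and replace $n$ by $n+h'$, with $h'$ averaged over $[H]$. Then apply the Cauchy–Schwarz inequality in $(x,n)$ to remove $f_{P_*}(x)$. When $P-P_*$ has degree $1$, the arguments of its two factors differ by a vector independent of $n$, so these factors merge. We obtain
$$\Lambda(\mathcal P)\le\Lambda(\mathcal P')^{1/2}+2H/M^3.\tag{3}$$

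To see that the process stops, let $\nu_j$ be the number of distinct leading terms of degree $j$ in the system. In the first case above, $\nu_{\deg P_*}$ drops by one and the higher entries are unchanged. In the second case the largest degree drops. So $(\nu_D,\dots,\nu_1)$ decreases lexicographically at each step.

After $t$ steps the system has at most $x_t:=2^t|B_k|$ members. Define $\ell_0(x):=2x$ and $\ell_j(x):=\ell_{j-1}^{(x+1)}(x)$. Starting at time $t$, by the time $t'$ with $x_{t'}=\ell_j(x_t)$ either the process has stopped or $(\nu_D,\dots,\nu_{j+1})$ has decreased. This follows by induction on $j$, because $\nu_j\le x_t$ at time $t$.

The function $\ell_1$ is elementary, so $\ell_D$ has level $D+1$. Hence the number of steps is controlled, and so are the size and the coefficients of the final system. None of these depends on $H$.

In the final system, let $c_1(h),\dots,c_{s_0}(h)$ be the coefficients of $n$ in the differences $P-P_0$. They are non-zero elements of $\mathbb Z[h]^d$, and the $i$-th coordinate of each is zero or a form of degree $e_i-1$. Iterating (3) gives
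$$\mathbb E_{h\in[H]^r}\sup_{f_1,\dots,f_{s_0}}\Big|\mathbb E_{x\in Z}\,\mathbb E_{n\in[M^3]}f(x)\prod_{l=1}^{s_0}f_l(x+nc_l(h))\Big|\ge\gamma,\tag{4}$$
where $1/\gamma$ is controlled and independent of $H$.

*Step 2: passing to a cut norm.* Introduce a coordinate $u_{l,h}\in[M^2]$ for each $l\le s_0$ and $h\in[H]^r$, and put
$$g(x,u):=f\Big(x+\sum_{l,h}u_{l,h}c_l(h)\Big).$$
Fix $h$ in (4). Translate $x$ so that $f(x)$ becomes $g(x,u)$, and replace $n$ by $n-\sum_lu_{l,h}$. The first change is exact, and the second costs at most $2s_0/M$. The factor $f_l$ no longer depends on $u_{l,h}$. Averaging over $u$ and then fixing $n$, we find
$$\mathbb E_{h\in[H]^r}\|g\|_{\{\{u_{1,h}\},\dots,\{u_{s_0,h}\}\}}\ge\gamma/2 .$$

Apply Lemma 4.1 $d$ times with empty $\mathcal K_i$, each time regarding the tuple $\mathbf i$ as the new index. We obtain an integer $t$, and a list $\mathcal W$ of pairs $(l,W)$ with $l\le s_0$, $W\subseteq[t]$ and $|W|=2^d\ge d$, such that
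$$\mathbb E_{h^{(1)},\dots,h^{(t)}\in[H]^r}\|g\|_{\{J_{l,W}:(l,W)\in\mathcal W\}}\ge\gamma_1,\qquad J_{l,W}:=\{u_{l,h^{(a)}}:a\in W\}.\tag{5}$$
Here $t$, $|\mathcal W|$ and $1/\gamma_1$ are elementary functions of $s_0$ and $1/\gamma$. So they are controlled and independent of $H$. Repeating an entry if necessary, we may assume $|\mathcal W|\ge2$.

*Step 3: extracting homogeneous vectors.* Let $V_l\subseteq\mathbb Q^d$ be the span of the vector coefficients of the polynomial $c_l$. The coefficient of a monomial of degree $j$ is supported on the coordinates of weight $j+1$. So each non-zero coefficient is homogeneous.

If $U$ is a proper subspace of $V_l$, the Schwartz–Zippel lemma shows that $c_l(h)\in U$ with probability at most $D/H$. Thus the vectors $c_l(h^{(a)})$ with $a\in W$ span $V_l$, except with probability at most $dD/H$. Take $H:=\lceil2dD|\mathcal W|/\gamma_1\rceil$. We can then fix $h^{(1)},\dots,h^{(t)}$ so that all these spans are full and the cut norm in (5) is at least $\gamma_1/2$.

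By Cramer's rule, for each $(l,W)\in\mathcal W$ there is an integer vector $\xi^{l,W}$ of controlled size, supported on the coordinates in $J_{l,W}$, such that
$$w_{l,W}:=\sum_h\xi^{l,W}_{l,h}\,c_l(h)$$
is a non-zero multiple of a coefficient of $c_l$. In particular $w_{l,W}$ is homogeneous.

In an average attaining the cut norm, replace $u$ by $u+\sum t_{l,W}\xi^{l,W}$, with each $t_{l,W}$ averaged over $[M]$. The error is at most a controlled multiple of $1/M$. The factor attached to $J_{l,W}$ does not depend on $t_{l,W}$. Finally, fix $u$ by the pigeonhole principle, translate $x$, and change the sign of one factor if necessary. This gives (2) with a controlled $K$. ∎

## 6. Dual functions and a compactness property

For the next three sections we fix $p$ and $v_1,\dots,v_s$ as in Definition 3.2. Let $\mathcal C_j$ be the convex hull of $\mathcal D_j\cup(-\mathcal D_j)$. Both $\mathcal D_j$ and $\mathcal C_j$ are invariant under translation. The class $\mathcal C_0$ consists of constants, and $\mathcal D_j=-\mathcal D_j$ for $j\ge1$.

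The class $\mathcal C_j$ is closed under products. Indeed, if $F,F'\in\mathcal D_j$ are formed from $f_\omega$ and $f'_\omega$, then
$$F(x)F'(x)=\mathbb E_{u\in\mathbb F_p^j}\Big(\mathbb E_{h\in\mathbb F_p^j}\prod_{\omega\ne0}f_\omega(x+\omega\cdot h)f'_\omega(x+\omega\cdot u+\omega\cdot h)\Big),$$
and the inner average lies in $\mathcal D_j$ for each $u$.

The next lemma is a finitary version of the statement that $\mathcal D_j$ is an isometric extension of $\mathcal D_{j-1}$ in the direction $v_j$.

**Lemma 6.1** (Compactness). *Let $j\ge1$ and $F=(F_1,\dots,F_q)\in\mathcal D_j^q$. There is a function $\rho(x,x')$, defined when $x'-x\in\mathbb F_pv_j$, with the following properties.*

1. *$\|F(x)-F(x')\|_\infty^2\le4q\,\rho(x,x')$.*
2. *If $u'-u\in\mathbb F_pv_j$, then $x\mapsto\rho(x+u,x+u')$ lies in $\mathcal C_{j-1}$.*
3. *For $0<\eta\le1$ there is a colouring of $X$ with at most $(9/\eta)^{16q/\eta^2}$ colours such that $\rho(x,x')\le\eta$ whenever $x'-x\in\mathbb F_pv_j$ and $x,x'$ have the same colour.*

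*Proof.* Let $\ell:=x+\mathbb F_pv_j$. Separating the last coordinate of $\omega$ in the definition of $F_i$ gives
$$F_i(x)=\mathbb E_{z\in\ell}K_i(x,z)f_{(0,1)}(z),\qquad K_i(x,z):=\mathbb E_{h\in\mathbb F_p^{j-1}}\Phi_0(x,h)\Phi_1(z,h),$$
where $\Phi_a(x,h):=\prod_{\omega\in\{0,1\}^{j-1}\setminus\{0\}}f_{(\omega,a)}(x+\omega\cdot h)$. Define
$$\rho(x,x'):=\frac1q\sum_{i=1}^q\mathbb E_{z\in\ell}\Big(\frac{K_i(x,z)-K_i(x',z)}2\Big)^2 .$$

Property 1 follows from the Cauchy–Schwarz inequality.

For property 2, note that $x\mapsto K_i(x+u,x+u'')$ lies in $\mathcal D_{j-1}$ for all fixed $u,u''$. Writing $z=x+u+av_j$ with $a\in\mathbb F_p$, we see that $\rho(x+u,x+u')$ is an average of squares of elements of $\mathcal C_{j-1}$.

For property 3, fix $\ell$ and $i$. We have $K_i(x,\cdot)=T\Phi_0(x,\cdot)$, where $T:L^2(\mathbb F_p^{j-1})\to L^2(\ell)$ has kernel $\Phi_1$ and both spaces carry probability measure. The Hilbert–Schmidt norm of $T$ is at most $1$, so at most $16/\eta^2$ of its singular values exceed $\eta/4$.

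Project $\Phi_0(x,\cdot)$ onto the corresponding singular directions, and partition the unit ball there into at most $(9/\eta)^{16/\eta^2}$ sets of diameter at most $\eta/2$. If $x,x'\in\ell$ fall in the same set, then $\|K_i(x,\cdot)-K_i(x',\cdot)\|_2\le\eta$. Colour $x$ by the list of its $q$ sets, reusing the same colours on every line $\ell$. ∎

## 7. Cells of dual functions

**Definition 7.1** (Cells). The only *cell of order $0$* is $X$. For $j\ge1$, a *cell of order $j$ and complexity $q$* is a set
$$S=\{x\in S':F(x)\in I\},$$
given together with this description. Here $S'$ is a cell of order $j-1$, called the *parent* of $S$, $F=(F_i)$ is a tuple of at most $q$ functions in $\mathcal D_j$, and $I=\prod_iI_i$ is a product of intervals. We require that:

- $|S|\ge|S'|/q$;
- for every $\eta>0$, at most $q\sqrt\eta\,|S'|$ points $x\in S'$ have some $F_i(x)$ within $\eta$ of an endpoint of $I_i$.

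Both requirements are relative to the parent. The complexity of $S$ says nothing about the density of $S'$ in $X$, which will be far smaller than $1/q$.

A cell of complexity $q$ also has every larger complexity. Translating a cell preserves its complexity and those of its ancestors. A cell of order $j-1$ can be viewed as a cell of order $j$ and complexity $1$ that is its own parent, by taking $F=1$ and $I=\mathbb R$.

**Lemma 7.2** (Splitting). *There is an increasing elementary function $E$ with the following property. Let $S$ be a cell of order $j\ge1$ and complexity $q$, and let $G_1,\dots,G_q\in\mathcal C_j$. Then there are a random cell $T\subseteq S$, with the same parent as $S$ and complexity $E(q)$, and a non-empty subset $T^\circ\subseteq T$, such that:*

1. *each $G_i$ varies by at most $1/q$ on $T^\circ$;*
2. *if $y$ is uniform in $T$, then $y$ is $1/q$-close to uniform on $S$, and $y\in T^\circ$ with probability at least $1-1/q$.*

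Here and below, probabilities include the choice of the cell. For $j=0$ the conclusion holds with $T=T^\circ=X$.

*Proof.* Each $G_i$ is the mean of a random element of $\mathcal D_j$. Take $32q^4$ independent samples for each $i$. By Chebyshev's inequality, at a given point their average differs from $G_i$ by more than $1/4q$ with probability at most $1/2q^2$. So we can fix the samples in such a way that all $q$ averages are accurate to within $1/4q$ on a set $S^\circ\subseteq S$ with $|S^\circ|\ge(1-1/2q)|S|$. Call the sampled functions $F'_1,\dots,F'_{q'}$, where $q'=32q^5$.

Let $\kappa:=1/2q$. For $\theta$ uniform in $[0,\kappa)$ and any real $t$, the mean of $\operatorname{dist}(t,\theta+\kappa\mathbb Z)^{-1/2}$ is at most $3\kappa^{-1/2}$. Hence we can fix $\theta$ with
$$\mathbb E_{x\in S'}\sum_{a\le q'}\operatorname{dist}(F'_a(x),\theta+\kappa\mathbb Z)^{-1/2}\le3q'\kappa^{-1/2},$$
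where $S'$ is the parent of $S$. By Markov's inequality, for every $\eta>0$ at most $3q'\kappa^{-1/2}\sqrt\eta\,|S'|$ points of $S'$ have some $F'_a(x)$ within $\eta$ of $\theta+\kappa\mathbb Z$.

Partition $S$ according to the intervals of $\theta+\kappa\mathbb Z$ that contain the values $F'_a(x)$. There are at most $(4q+2)^{q'}$ pieces. Discard those of size less than $|S|/(2q(4q+2)^{q'})$, and those that miss $S^\circ$.

The remaining pieces $T$ are cells with parent $S'$ and complexity elementary in $q$. The sets $T^\circ:=T\cap S^\circ$ together contain at least $(1-1/q)|S|$ points. On each $T^\circ$, every $G_i$ varies by at most $\kappa+2/4q=1/q$. Choose $T$ with probability proportional to its size. ∎

## 8. A tower of cells, and the proof of Theorem 3.3

We now assume the hypothesis of Theorem 3.3. It enters only through the following lemma.

**Lemma 8.1** (Tiling an invariant colouring). *There is a function $L_1=L_1(a,r)$ of level $\lambda$ with the following property. Let $2\le L\le a$, and let $v\in[-a,a]^d$ be primitive and homogeneous. Suppose that $B_{L_1}$ is coloured with $r$ colours, and that points differing by a multiple of $v$ have the same colour. Then there is a random monochromatic $L$-grid in $B_{L_1}$, a uniform point of which is $1/a$-close to uniform on $B_{L_1}$.*

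*Proof.* Extend the colouring to $\mathbb Z^d$, keeping it invariant under $v$. Reorder the coordinates so that the last one has the same weight as $v$. The Euclidean algorithm, applied to the coordinates of that weight, gives $g\in GL_d(\mathbb Z)$ which commutes with the dilations and sends the last basis vector to $v$. The entries of $g$ and $g^{-1}$ are elementary in $a$. After composition with $g$, the colouring depends only on the first $d-1$ coordinates. Let $e'$ be their weight vector, and let $B'_N$ denote the corresponding boxes.

Put $\varepsilon:=1/3a$. Choose $L_0\ge2$, elementary in $a$, so that all but a proportion $\varepsilon$ of the points $z\in B_{L_0}$ satisfy
$$z+g^{-1}B_L\subseteq B_{L_0}.\tag{6}$$

Let $N_1:=N_{e'}(L_0,r/\varepsilon)$, and partition $\mathbb Z^{d-1}$ into translates of $B'_{N_1}$. From each translate remove disjoint monochromatic $L_0$-grids for as long as possible. By the choice of $N_1$, less than a proportion $\varepsilon$ of the translate remains. The grids removed have step at most $N_1$; when $d=1$ we take the step to be $1$.

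If $P$ is one of these grids, then $P\times\mathbb Z$ can be partitioned into $d$-dimensional $L_0$-grids of the same step. Applying $g$, we obtain disjoint monochromatic sets $x+n\circ gB_{L_0}$, with diameters elementary in $a$ and $N_1$. If $L_1$ is a large enough elementary function of $a$ and $N_1$, those contained in $B_{L_1}$ cover all but a proportion $2\varepsilon$ of it.

Choose one of these sets uniformly, choose $z$ uniformly subject to (6), and output the grid $x+n\circ(gz+B_L)$. It lies in the chosen set, so it is monochromatic. A uniform point of it is $3\varepsilon$-close to uniform on $B_{L_1}$. ∎

We next fix the parameters for one step of the tiling. Given $q\ge2$, define in turn
$$a:=36q^6,\qquad\varepsilon:=1/a,\qquad\eta:=\varepsilon^2/8q,$$
$$L_1:=L_1\big(a,(2a+1)^q\big),\qquad L_2:=W_e\big(L_1,(9/\eta)^{16q/\eta^2}\big).\tag{7}$$
Since $\lambda\ge C_0$, there are increasing functions $\Psi$ and $\Gamma$ of level $\lambda$ with
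$$\Psi(q)\ge q+E\big(aq|B_{L_1}|\big),\qquad\Gamma(q)\ge8qa^2|B_{L_2}|^2 .$$
Tiling a cell of complexity $q$ will raise its complexity to $\Psi(q)$, and will take at most $\Gamma(q)$ operations on its parent.

Now set $Q_s:=Q$, and for $j=s,s-1,\dots,1$ put
$$J_j:=\Gamma\big(\Psi^{(Q_j)}(Q_j)\big),\qquad Q_{j-1}:=Q_jJ_j .$$
Thus $Q_{j-1}=\Theta(Q_j)$, where $\Theta(x):=x\,\Gamma(\Psi^{(x)}(x))$ is increasing and has level $\lambda+1$.

**Definition 8.2** (Age). The cell of order $0$ has every age. For $j\ge1$ and $0\le t\le Q_j$, a cell of order $j$ has *age $t$* if it has complexity $\Psi^{(t)}(Q_j)$ and its parent has age $tJ_j$.

A cell of age $t$ also has every larger age up to $Q_j$, and translation preserves age. Lemma 7.2 lets us split a cell of order $j$ and age $t<Q_j$ with respect to at most $Q_j$ functions of $\mathcal C_j$. The result has age $t+1$, and all errors are at most $1/Q_j$.

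**Proposition 8.3** (Tiling a cell). *Let $0\le j\le s$, let $S$ be a cell of order $j$ and age $t<Q_j$, and let $2\le L\le Q_j$. Then there are a random cell $S^*$ of order $j$ and age $t+1$, and a random integer $1\le n^*\le Q_0Q_1\cdots Q_{j-1}$, with the following property. If, given $(S^*,n^*)$, the points $y\in S^*$ and $\sigma\in B_L$ are uniform and independent, then $y+n^*\circ\sigma$ is $1/Q_j$-close to uniform on $S$.*

*Proof.* We induct on $j$. For $j=0$ take $S^*=X$ and $n^*=1$.

Let $j\ge1$, and write $S=\{x\in S':F(x)\in I\}$. Put $q:=\Psi^{(t)}(Q_j)\ge Q_j$, and use the parameters (7) for this $q$. Put $\delta:=1/Q_{j-1}\le1/\Gamma(q)$. Let $\rho$ and a colouring $\chi$ of $X$ be given by Lemma 6.1, applied to $F$ and $\eta$.

Say that $y\in X$ is *flat for the step $n$* if
$$\|F(y+n\circ\tau)-F(y+n\circ\tau')\|_\infty\le\varepsilon\qquad\text{for all }\tau,\tau'\in B_{L_1}\text{ with }\tau'-\tau\in\mathbb Zv_j .$$
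We first tile the parent $S'$ by flat grids, then make $F$ almost constant, and finally keep the grids that belong to $S$.

*Step 1: one trial.* Let $R$ be a cell of order $j-1$ and age $u\le Q_{j-1}-2$. Apply the induction hypothesis to $R$ with grid size $L_2$, obtaining a random cell and a step $n$. Split this cell with respect to the functions
$$y\mapsto\rho(y+n\circ\sigma,\,y+n\circ\sigma'),\qquad\sigma,\sigma'\in B_{L_2},\quad\sigma'-\sigma\in\mathbb Zv_j .$$
These are defined because $v_j$ is homogeneous. They lie in $\mathcal C_{j-1}$, and there are at most $|B_{L_2}|^2\le Q_{j-1}$ of them.

We get a random cell $T$ of age $u+2$. For uniform $y\in T$ and $\sigma\in B_{L_2}$, the point $y+n\circ\sigma$ is $2\delta$-close to uniform on $R$, and $y\in T^\circ$ with probability at least $1-\delta$.

Fix a point $y_0\in T^\circ$. By Theorem 2.3, the colouring $\sigma\mapsto\chi(y_0+n\circ\sigma)$ of $B_{L_2}$ has a monochromatic grid $P=b+n'\circ B_{L_1}$. Let $\sigma,\sigma'\in P$ differ by a multiple of $v_j$. The corresponding value of $\rho$ is at most $\eta$ at $y_0$, and hence at most $\eta+\delta\le2\eta$ throughout $T^\circ$. Since $8q\eta=\varepsilon^2$, Lemma 6.1 shows that $y+n\circ b$ is flat for the step $nn'$ whenever $y\in T^\circ$.

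Now toss an independent coin with success probability $|B_{L_1}|/|B_{L_2}|$.

- On success, output the cell $U:=T+n\circ b$ and the step $n_1:=nn'$. The *output point* is $y+n_1\circ\tau$, with $y\in U$ and $\tau\in B_{L_1}$ uniform.
- On failure, choose $\sigma\in B_{L_2}\setminus P$ uniformly and output the cell $T+n\circ\sigma$. The *output point* is uniform in this cell.

The output point has the same law as the point $y+n\circ\sigma$ above, so it is $2\delta$-close to uniform on $R$. After a failure we are left with a cell of order $j-1$, and no condition of order $j$ has been imposed. So we can try again with the same chance of success.

*Step 2: repeating the trial.* Start with $R=S'$, and repeat the trial until it succeeds, at most $a|B_{L_2}|$ times. All the cells that occur have age at most
$$tJ_j+2a|B_{L_2}|\le(t+1)J_j\le Q_{j-1},$$
so every trial is legitimate. The errors add up to at most $2\delta a|B_{L_2}|\le\varepsilon$. The probability that all the trials fail is at most $\exp(-a)\le\varepsilon$.

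Conditioning on success, we get a random cell $U$ of order $j-1$ and age $(t+1)J_j$, and a random step $n_1$. For uniform $y\in U$ and $\tau\in B_{L_1}$, the point $y+n_1\circ\tau$ is $2\varepsilon$-close to uniform on $S'$. Since the coins were independent of the cells, $y$ is flat for $n_1$ with probability at least $1-\delta\ge1-\varepsilon$.

*Step 3: making $F$ almost constant.* View $U$ as a cell of order $j$. Apply Lemma 7.2, with parameter $aq|B_{L_1}|$, to the functions $y\mapsto F_i(y+n_1\circ\tau)$ with $\tau\in B_{L_1}$. This gives a random cell $V$ with parent $U$ and complexity $\Psi(q)$. So $V$ has age $t+1$.

Call $y\in V$ *good* if it lies in $V^\circ$ and is flat for $n_1$. A uniform $y\in V$ is good with probability at least $1-3\varepsilon$, and $y+n_1\circ\tau$ is $3\varepsilon$-close to uniform on $S'$.

Suppose that $V$ has a good point $y_1$. On each line in the direction $v_j$ that meets $B_{L_1}$, pick one point $\tau_0\in B_{L_1}$. Give every $\tau\in B_{L_1}$ on that line the colour $c(\tau)$ obtained by rounding the entries of $F(y_1+n_1\circ\tau_0)$ to multiples of $\varepsilon$. If $V$ has no good point, put $c(\tau):=0$ for all $\tau$. In either case there are at most $(2a+1)^q$ colours, and
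$$\|F(y+n_1\circ\tau)-c(\tau)\|_\infty\le3\varepsilon\qquad\text{for all good }y\text{ and all }\tau\in B_{L_1}.$$

By Lemma 8.1, choose a random monochromatic grid $b'+n''\circ B_L\subseteq B_{L_1}$, and let $c$ be its colour. Put
$$S^*:=V+n_1\circ b',\qquad n^*:=n_1n''=nn'n''.$$
The box $B_{L_2}$ contains an $L$-grid of step $n'n''$, so $n'n''\le L_2\le Q_{j-1}$. Hence $n^*$ obeys the required bound.

Let $x:=y+n^*\circ\sigma$, with $y\in S^*$ and $\sigma\in B_L$ uniform. Then
$$x\text{ is }4\varepsilon\text{-close to uniform on }S',\qquad\mathbb P\big(\|F(x)-c\|_\infty>3\varepsilon\big)\le3\varepsilon .\tag{8}$$

*Step 4: restricting to $S$.* The events $c\in I$ and $x\in S$ agree unless one of the following happens: $x\notin S'$; some $F_i(x)$ is within $3\varepsilon$ of an endpoint of $I_i$; or $\|F(x)-c\|_\infty>3\varepsilon$. By (8) and Definition 7.1, they disagree with probability at most $7\varepsilon+q\sqrt{3\varepsilon}$. Using (8) again, for every $Y\subseteq X$ we have
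$$\Big|\mathbb P(c\in I,\ x\in Y)-\frac{|Y\cap S|}{|S'|}\Big|\le11\varepsilon+q\sqrt{3\varepsilon}\le3q\sqrt\varepsilon=\frac1{2q^2}.$$

Since $|S|/|S'|\ge1/q$, the event $c\in I$ has positive probability, and conditionally on it $x$ is $1/q$-close to uniform on $S$. This event is determined before $y$ and $\sigma$ are drawn. So conditioning $(S^*,n^*)$ on it proves the proposition. ∎

*Proof of Theorem 3.3.* View $X$ as a cell of order $s$ and age $0$, and split it with respect to $F$. This gives a random cell $T$ of age $1<Q$. Let $c$ be the value of $F$ at some point of $T^\circ$. Apply Proposition 8.3 to $T$, let $y$ be uniform in $S^*$, and put $n:=n^*$. Then
$$n\le Q_0^s=\big(\Theta^{(s)}(Q)\big)^s.$$

The point $y+n\circ\sigma$ is $2/Q$-close to uniform on $X$, and it lies in $T^\circ$ with probability at least $1-2/Q$. Hence $\mathbb E|F(y+n\circ\sigma)-c|\le1/Q+4/Q$. ∎

This completes the proof of Theorem 2.2, and with it the proofs of Theorems 1.3 and 1.4.

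## 9. Discussion

The bounds are explicit but very large. Gowers's problem of finding a tower of exponentials of fixed height for every pattern is not settled by this paper. Nor do we obtain a single primitive recursive bound in all of $d,D,k,m$. For $D=1$ such a bound would follow from [22].

Each dimension costs two levels. One comes from iterating $\Psi$ in Section 8. The other comes from iterating $\Theta$, once for each order of the dual function in each density increment. The size of the pattern affects only the number of these iterations.

Taking $d=2$ gives primitive recursive bounds for polynomial constellations of any fixed degree in dense sets of Gaussian integers. Theorem 1.4 is the kind of input that an effective polynomial version of [26] would need. One would also have to verify polynomial correlation estimates for a majorant of the Gaussian primes, and we have not done so.

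Finally, the argument does not reach the density polynomial Hales–Jewett conjecture. Step 3 of Section 5 uses that the values of $c_l(h)$ lie in a space of bounded dimension, so that boundedly many of them span it. For set-polynomials the corresponding space has unbounded dimension.
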